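\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{question}[theorem]{Question}
\makeatletter
\let\c@equation\c@theorem
\makeatother

\newcommand{\kk}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\sS}{\mathcal S}
\newcommand{\mf}{\mathfrak}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\Kdim}{Kdim}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}

\title[Affine noetherian algebras of infinite Krull dimension]
{An affine noetherian algebra\\ need not have finite Krull dimension}
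\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The enveloping algebra of the positive Witt algebra was a natural candidate for a finitely generated noetherian algebra of infinite Krull dimension, until Sierra and Walton showed that it is not noetherian. We prove that such algebras exist over every field. Our examples are simple domains, and their Krull dimension can be made to exceed any given countable ordinal. Over $\CC$ this is best possible. The examples are not finitely presented, and over $\CC$ they remain noetherian after tensoring with any commutative noetherian algebra.

The main tool is a criterion for quantum tori of arbitrary rank: such a torus is noetherian if and only if it does not contain infinitely many independent commuting monomials. We also use it to build a finitely presented noetherian crossed product of a principal ideal domain by a group that is not polycyclic-by-finite.
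\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Throughout, $\kk$ is a field, \emph{affine} means finitely generated as an algebra, and \emph{noetherian} means left and right noetherian. Krull dimension, written $\Kdim$, is that of Gabriel and Rentschler \cite[Chapter~6]{MR}. Every noetherian module has a Krull dimension, which is an ordinal if the module is nonzero.

Sierra and Walton \cite{SW} conjectured that the enveloping algebra $U(L)$ of a Lie algebra in characteristic zero is noetherian only if $L$ is finite dimensional. They proved this for the Witt algebra and its positive part $W_+$. Further cases are now known; see \cite{BI, Ma} and the references there. The conjecture expresses a broader expectation, that an algebra which is both affine and noetherian should behave like a finite dimensional space. We consider two forms of this expectation.

\begin{question}\label{ques:main}
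Let $A$ be an affine noetherian algebra, say over $\CC$.
\begin{enumerate}
\item[(a)] Is the Krull dimension of $A$ finite?
\item[(b)] Is $A$ finitely presented?
\end{enumerate}
\end{question}

If $U(L)$ is noetherian then $L$ is finitely generated, and $\Kdim U(\mf n)=\dim\mf n$ for a finite dimensional nilpotent Lie algebra $\mf n$. So a positive answer to (a) would imply the conjecture for $W_+$ and for every other residually nilpotent Lie algebra. This is one of the three cases to which Mathieu \cite{Ma} has reduced the conjecture.

Without the affine hypothesis, (a) fails by Nagata's commutative example, and every ordinal is the Krull dimension of a commutative noetherian domain \cite{GR}. As for (b), Resco and Small \cite{RS} found a counterexample over an imperfect field; see also \cite{Gr}. Their algebra stops being noetherian when the base field is extended, and Passman and Small \cite{PS} found the same instability in characteristic zero. By a theorem of Bell \cite{Be}, such instability cannot occur for affine algebras over an uncountable algebraically closed field. To our knowledge, both parts of Question~\ref{ques:main} have remained open over $\CC$.

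We answer both in the negative. Following \cite{ASZ}, an algebra $A$ is \emph{strongly noetherian} if $A\otimes_\kk Z$ is noetherian for every commutative noetherian $\kk$-algebra $Z$. It is \emph{universally noetherian} if this holds for every noetherian $\kk$-algebra $Z$.

\begin{theorem}\label{thm:main}
Let $\kk$ be any field and let $\alpha$ be a countably infinite ordinal. There is an affine simple noetherian domain $R$ over $\kk$ whose left and right Krull dimensions are at least $\alpha$, and which is not finitely presented. If $\kk$ is uncountable, then $R$ is strongly noetherian.
\end{theorem}

Over $\CC$ the range of $\alpha$ cannot be enlarged; see Proposition~\ref{prop:countable}. The algebra $R$ is built from rings of the following kind.

\begin{definition}\label{def:torus} {} [$C_q[\Lambda]$]
Let $C$ be a commutative ring, $\Lambda$ a free abelian group with basis $\{e_i\}$, and $q:\Lambda\times\Lambda\to C^\times$ an alternating bicharacter. The \emph{quantum torus} $C_q[\Lambda]$ is the $C$-algebra with generators $x_i^{\pm1}$ and relations $x_ix_j=q(e_i,e_j)x_jx_i$. The ordered monomials $x^\mu$, for $\mu\in\Lambda$, form a $C$-basis, and $x^\mu x^\nu=q(\mu,\nu)x^\nu x^\mu$. A subgroup of $\Lambda$ is \emph{isotropic} if $q$ is trivial on it.
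\end{definition}

In finite rank these rings are noetherian whenever $C$ is. Over a field, McConnell and Pettit \cite{MP} showed that generic parameters give Krull dimension $1$ in every positive finite rank, and Brookes \cite{Br} showed that in general the Krull dimension is the largest rank of an isotropic subgroup. We prove a counterpart in infinite rank.

\begin{theorem}\label{thm:torus}
Let $K$ be a field. A quantum torus $K_q[\Lambda]$ is noetherian if and only if every isotropic subgroup of $\Lambda$ has finite rank.
\end{theorem}

Theorem~\ref{thm:torus} supplies noetherian algebras of large Krull dimension on infinitely many generators $x_i$, $i\in\ZZ$. To make them affine one would like to adjoin the shift $x_i\mapsto x_{i+1}$, as in P.~Hall's central extensions of $\ZZ\wr\ZZ$ \cite{Ha}. With scalar parameters this never gives a noetherian ring, because shift invariance forces the elements $x_ix_{-i}$ to commute with each other. We therefore let the parameters depend on a variable $u$ which is itself moved by the shift. This produces a family of quantum tori over a curve. We show that Theorem~\ref{thm:torus} applies to every fibre, and that this is enough.

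The same ideas have the following consequences.

\begin{corollary}\label{cor:main}
Let $\kk$ be uncountable.
\begin{enumerate}
\item[(a)] The algebra $R$ has cyclic modules of every finite projective dimension. Its global and injective dimensions are infinite.
\item[(b)] The algebra $R\otimes_\kk R^{\op}$ is not noetherian. Thus a strongly noetherian algebra need not be universally noetherian.
\item[(c)] There is a finitely presented $\kk$-algebra that is strongly but not universally noetherian. It is a crossed product of a commutative principal ideal domain by a finitely presented group containing $\ZZ\wr\ZZ$.
\end{enumerate}
\end{corollary}

We do not settle the Sierra--Walton conjecture. Our results show that it cannot be deduced from a general bound on the Krull dimension of affine noetherian algebras. Our algebras have exponential growth, so they also leave open whether a connected graded noetherian algebra can have infinite Gelfand--Kirillov dimension \cite{SZ}.

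Section~\ref{PRELIM} reduces the noetherian property of a family of quantum tori to that of its fibres. Theorem~\ref{thm:torus} is proved in Section~\ref{TORI} and Theorem~\ref{thm:main} in Section~\ref{PROOF}. Section~\ref{BOUND} gives the upper bound over $\CC$, and Section~\ref{CONSEQ} contains the proof of Corollary~\ref{cor:main}.

\section{Preliminaries}\label{PRELIM}

A \emph{crossed product} by a group $G$ is a $G$-graded ring $A=\bigoplus_{g\in G}A_g$ in which each $A_g$ contains a unit. For a subgroup $H$, put $A_H=\bigoplus_{g\in H}A_g$. For example, $C_q[\Lambda]$ is a crossed product by $\Lambda$, and the subring belonging to $H$ is the quantum torus $C_q[H]$. We use two standard facts.

\begin{lemma}\label{lem:crossed}
Let $A$ be a crossed product by $G$ and let $H$ be a subgroup of $G$.
\begin{enumerate}
\item[(a)] The ring $A$ is free over $A_H$ on each side. If $A$ is left noetherian, so is $A_H$.
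\item[(b)] If $H$ is normal, $G/H$ is finitely generated abelian, and $A_H$ is left noetherian, then $A$ is left noetherian.
\end{enumerate}
\end{lemma}

\begin{proof}
Homogeneous units indexed by coset representatives form a basis, so $AI\cap A_H=I$ for each left ideal $I$ of $A_H$. This gives (a). Part (b) is a case of \cite[Theorem~1.5.12]{MR}.
\end{proof}

The opposite ring of $C_q[\Lambda]$ is $C_{q^{-1}}[\Lambda]$, and $q$ and $q^{-1}$ have the same isotropic subgroups. It is therefore enough to argue with left modules.

\begin{notation}\label{not:S} [$\sS_B$]
Let $C$ be a commutative noetherian domain and let $B\subseteq\Lambda$ be a subgroup of finite rank. Then $B$ is finitely generated and $C_q[B]$ is a noetherian domain. Let $\sS_B=C_q[B]\smallsetminus\{0\}$. This is an Ore set in $C_q[B]$ that is stable under conjugation by every monomial. Hence it is an Ore set in $C_q[H]$ whenever $B\subseteq H\subseteq\Lambda$, and $\sS_B^{-1}C_q[H]$ is a crossed product of a division ring by $H/B$.
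\end{notation}

\begin{lemma}\label{lem:torsion}
In Notation~\ref{not:S}, put $T=C_q[\Lambda]$ and $\sS=\sS_B$, and let $a\in T$. Suppose that $T/Ts$ is noetherian for every $s\in\sS$, and that $\sS^{-1}(T/Ta)$ is a noetherian $\sS^{-1}T$-module. Then $T/Ta$ is noetherian.
\end{lemma}

\begin{proof}
Let $I$ be a left ideal containing $a$. Choose a finitely generated left ideal $J$ with $a\in J\subseteq I$ and $\sS^{-1}J=\sS^{-1}I$. Then $I/J$ lies in the $\sS$-torsion submodule $N$ of $T/J$. It suffices to show that $N$ is noetherian.

There is a subgroup $H\supseteq B$ of finite rank such that $J=TJ'$ for a left ideal $J'$ of the noetherian ring $T'=C_q[H]$. As a $T'$-module,
\[
T/J=\bigoplus_{\lambda\in\Lambda/H}x^\lambda\otimes(T'/J').
\]
Let $N'$ be the $\sS$-torsion submodule of $T'/J'$. Since $x^\lambda$ normalizes $\sS$, the torsion submodule of the summand indexed by $\lambda$ is $x^\lambda\otimes N'$. Thus $N=T\otimes_{T'}N'$ is finitely generated. Being torsion, it is a quotient of a finite direct sum of modules $T/Ts$ with $s\in\sS$, so it is noetherian.
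\end{proof}

For a prime ideal $\mf p$ of $C$ with residue field $\kappa(\mf p)$, we call $\kappa(\mf p)\otimes_CC_q[\Lambda]$ a \emph{fibre} of $C_q[\Lambda]$. It is a quantum torus over $\kappa(\mf p)$.

\begin{proposition}\label{prop:fibres}
Let $C$ be a commutative noetherian ring. If all fibres of $T=C_q[\Lambda]$ are noetherian, then so is $T$.
\end{proposition}

\begin{proof}
Suppose that $T$ is not left noetherian. Factor out an ideal $\mf a$ of $C$ that is maximal subject to $T/\mf aT$ not being left noetherian. We may then assume that $T/\mf bT$ is left noetherian for every nonzero ideal $\mf b$ of $C$.

The module $C$ has a finite filtration with factors $C/\mf p_i$, where the $\mf p_i$ are prime. Since $T$ is free over $C$, it has a finite filtration with factors $T/\mf p_iT$. So some $\mf p_i$ is zero, and $C$ is a domain. Lemma~\ref{lem:torsion}, with $B=0$ and $a=0$, now shows that $T$ is left noetherian. This is a contradiction.
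\end{proof}

\section{Quantum tori of infinite rank}\label{TORI}

In this section $K$ is a field and $T=K_q[\Lambda]$. For $\mu\in\Lambda$, write
\[
\mu^\perp=\{\lambda\in\Lambda \mid q(\mu,\lambda)=1\}.
\]
We analyze modules induced from a subtorus of finite rank by Clifford theory. The key point is that the relevant stabilizers are almost contained in subgroups of the form $\mu^\perp$.

\begin{notation}\label{not:P} [$B$, $B'$, $\beta$, $Q$, $E$, $P$, $V^\tau$]
Let $B=B'\oplus\ZZ\beta$ be a subgroup of $\Lambda$ of finite rank, where $\beta\neq0$. Let $Q$ be the subgroup of $K^\times$ generated by $q(B,B)$; it is finitely generated. Let $E$ be the division ring of fractions of $K_q[B']$, put $y=x^\beta$, and let
\[
P=\sS_{B'}^{-1}K_q[B]=E[y^{\pm1};\phi],
\]
where $\phi$ is conjugation by $y$.

A character $\tau:B\to K^\times$ defines an automorphism $x^\nu\mapsto\tau(\nu)x^\nu$ of $P$, which we also call $\tau$. For a $P$-module $V$, let $V^\tau$ be $V$ with the action $r\cdot v=\tau(r)v$.
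\end{notation}

\begin{lemma}\label{lem:det}
Let $V$ be a nonzero $P$-module of finite dimension over $E$. There is a nonzero $\mu\in B$ such that $\tau(\mu)\in Q$ for every character $\tau$ with $V^\tau\cong V$.
\end{lemma}

\begin{proof}
Let $\mathcal M=\{cx^\nu\mid c\in K^\times,\ \nu\in B'\}$. This is a group, and $\mathcal M/Q$ is abelian. Let $\deg:\mathcal M/Q\to B'$ send $cx^\nu$ to $\nu$.

Fix a translation invariant total order on $B'$. Taking leading terms is multiplicative on $K_q[B']\smallsetminus\{0\}$, so it extends to a homomorphism $E^\times\to\mathcal M$. Let $d=\dim_EV$. Composing the Dieudonn\'e determinant with the induced map from the abelianization of $E^\times$ to $\mathcal M/Q$, we obtain a homomorphism
\[
\Delta:\GL_d(E)\to\mathcal M/Q.
\]
For every character $\tau$ and every $g\in\GL_d(E)$,
\begin{equation}\label{eq:Delta}
\Delta(\tau(g))=\tau(\deg\Delta(g))\,\Delta(g).
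\end{equation}
Indeed, both sides are homomorphisms in $g$, and they agree on elementary and on diagonal matrices. The automorphism $\phi$ comes from the character $q(\beta,-)$, whose values lie in $Q$. Hence $\Delta(\phi(g))=\Delta(g)$.

Write an $E$-basis of $V$ as a column $\mathbf v$. Then $y\mathbf v=Y\mathbf v$ for some $Y\in\GL_d(E)$. Replacing $\mathbf v$ by $g\mathbf v$ replaces $Y$ by $\phi(g)Yg^{-1}$. So $\Delta(Y)$ depends only on the isomorphism class of $V$. Put
\[
\nu=\deg\Delta(Y)\in B',\qquad \mu=d\beta-\nu .
\]
Then $\mu\neq0$, because $d>0$.

In $V^\tau$, the matrix of $y$ with respect to $\mathbf v$ is $\tau(\beta)\tau^{-1}(Y)$. By \eqref{eq:Delta}, its image under $\Delta$ is
\[
\tau(\beta)^d\,\tau(\nu)^{-1}\Delta(Y)=\tau(\mu)\Delta(Y).
\]
If $V^\tau\cong V$, this equals $\Delta(Y)$, and so $\tau(\mu)\in Q$.
\end{proof}

\begin{proposition}\label{prop:perp}
If $K_q[\mu^\perp]$ is left noetherian for every nonzero $\mu\in\Lambda$, then $T$ is left noetherian.
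\end{proposition}

\begin{proof}
It suffices to show that $T/Ta$ is noetherian for each nonzero $a\in T$. We use induction on the rank of a finitely generated subgroup $B$ with $a\in K_q[B]$. If $B=0$, then $a$ is a unit.

Otherwise, adopt Notation~\ref{not:P} and put $\widetilde T=\sS_{B'}^{-1}T$. By induction and Lemma~\ref{lem:torsion}, it suffices to show that
\[
\widetilde T/\widetilde Ta=\widetilde T\otimes_P(P/Pa)
\]
is noetherian. The module $P/Pa$ is finite dimensional over $E$, so it has finite length, and $\widetilde T$ is free over $P$. It is therefore enough to show that $\widetilde T\otimes_PV$ is noetherian when $V$ is a simple $P$-module of finite dimension over $E$.

As a $P$-module,
\[
\widetilde T\otimes_PV=\bigoplus_{\lambda\in\Lambda/B}x^\lambda\otimes V .
\]
The summand $x^\lambda\otimes V$ is the simple module $V^\tau$, where $\tau=q(-,\lambda)$. Let
\[
H=\{\lambda\in\Lambda\mid x^\lambda\otimes V\cong V\},
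\]
a subgroup containing $B$. By Lemma~\ref{lem:det}, there is a nonzero $\mu\in B$ with $q(\mu,H)\subseteq Q$. Thus $H/(H\cap\mu^\perp)$ embeds in $Q$ and is finitely generated. By hypothesis and Lemma~\ref{lem:crossed}(a), the ring $K_q[H\cap\mu^\perp]$ is left noetherian. By Lemma~\ref{lem:crossed}(b), so is $K_q[H]$, and hence so is $\widetilde T_H=\sS_{B'}^{-1}K_q[H]$. Consequently $W=\widetilde T_H\otimes_PV$ is a noetherian $\widetilde T_H$-module.

The isotypic components of the semisimple $P$-module $\widetilde T\otimes_PV$ are the subspaces $x^\lambda W$, for $\lambda\in\Lambda/H$. So any $\widetilde T$-submodule $N$ satisfies
\[
N=\bigoplus_{\lambda\in\Lambda/H}(N\cap x^\lambda W)=\bigoplus_{\lambda\in\Lambda/H}x^\lambda(N\cap W).
\]
Hence $N$ is generated by the finitely generated $\widetilde T_H$-module $N\cap W$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
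If $H$ is isotropic of infinite rank, then $K_q[H]$ is a commutative Laurent polynomial ring in infinitely many variables. By Lemma~\ref{lem:crossed}(a), $T$ is not noetherian.

Conversely, suppose that $T$ is not left noetherian. By Proposition~\ref{prop:perp}, there is a nonzero $\mu_1$ such that $K_q[\mu_1^\perp]$ is not left noetherian. Choose a homomorphism $\pi:\Lambda\to\ZZ$ with $\pi(\mu_1)\neq0$, and let $\Lambda_1=\mu_1^\perp\cap\ker\pi$. The group $\mu_1^\perp/\Lambda_1$ is cyclic, so $K_q[\Lambda_1]$ is not left noetherian, by Lemma~\ref{lem:crossed}(b).

Repeat the argument with $\Lambda_1$ in place of $\Lambda$, and continue. We obtain subgroups $\Lambda=\Lambda_0\supseteq\Lambda_1\supseteq\cdots$ and nonzero elements $\mu_n\in\Lambda_{n-1}$ such that $\Lambda_n\subseteq\mu_n^\perp$ and $\ZZ\mu_n\cap\Lambda_n=0$. The $\mu_n$ are linearly independent and generate an isotropic subgroup.
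\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{PROOF}

Fix a countably infinite ordinal $\alpha$. We first encode $\alpha$ in a translation invariant graph on $\ZZ$.

\begin{notation}\label{not:D} [$s_m$, $D$]
List the nonempty finite strictly decreasing sequences of ordinals less than $\alpha$, without repetition, as $s_1,s_2,\dots$. Call two sequences \emph{comparable} if one is an initial segment of the other. Let
\[
D=\{4^m-4^l\mid m>l\geq1,\ s_m\text{ and }s_l\text{ are comparable}\}.
\]
Note that $D$ contains no odd number. A set $F\subseteq\ZZ$ is a \emph{clique} if $j-i\in D$ for all $i<j$ in $F$.
\end{notation}

\begin{lemma}\label{lem:clique}
Every clique is finite.
\end{lemma}

\begin{proof}
Suppose that $F$ is an infinite clique. Replacing $F$ by $-F$ if necessary, we find $n_0<n_1<\cdots$ in $F$. For $j\geq1$ write $n_j-n_0=4^{m_j}-4^{l_j}$ with $m_j>l_j$. After passing to a subsequence, we may assume that $m_1<m_2<\cdots$.

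Let $1\leq i<j$, and write $n_j-n_i=4^m-4^l$ with $s_m$ and $s_l$ comparable. Then
\[
4^{m_j}+4^{l_i}+4^{l}=4^{m_i}+4^{l_j}+4^{m}.
\]
Comparing digits in base $4$ shows that the multisets $\{m_j,l_i,l\}$ and $\{m_i,l_j,m\}$ are equal. Since $m_j$ exceeds $m_i$ and $l_j$, we have $m=m_j$. Since $m_i\neq l_i$, we then have $l=m_i$. So the sequences $s_{m_j}$ are pairwise comparable. Their union is an infinite strictly decreasing sequence of ordinals, which is impossible.
\end{proof}

We now define the algebra. The reader interested in $\kk=\CC$ needs only the first of the two cases below.

\begin{notation}\label{not:R} [$k_0$, $K$, $p$, $a_n$, $c_n$, $f_n$, $C$, $T$, $\sigma$, $R$]
If $\kk$ is uncountable, let $k_0$ be its prime field and let $K=\kk$. Choose $p,a_1,a_2,\ldots\in K$ algebraically independent over $k_0$, and put $c_n=1$ for all $n$.

If $\kk$ is countable or finite, let $k_0=\kk$ and let $K=\kk(p,a_1,a_2,\dots)$ be a rational function field. Choose $c_n\in k_0(p,a_1,\dots,a_{n-1})^\times$ so that every element of $K^\times$ equals $c_n$ for some odd $n$.

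In either case, for $n\geq1$ define $f_n\in K[u]$ by
\[
f_n(u)=\begin{cases}1&\text{if }n\in D,\\ c_n(u-a_n)&\text{if }n\notin D.\end{cases}
\]
Let $C$ be the localization of $K[u^{\pm1}]$ at all the elements $f_n(p^iu)$, for $n\geq1$ and $i\in\ZZ$. Let $\Lambda=\bigoplus_{i\in\ZZ}\ZZ e_i$, and let $T=C_q[\Lambda]$ be the quantum torus with relations
\begin{equation}\label{eq:rels}
x_ix_j=f_{j-i}(p^iu)\,x_jx_i\qquad(i<j).
\end{equation}
There is a $K$-algebra automorphism $\sigma$ of $T$ with $\sigma(u)=pu$ and $\sigma(x_i)=x_{i+1}$. Put
\[
R=T[t^{\pm1};\sigma].
\]
This is a crossed product of $C$ by $\Lambda\rtimes\ZZ=\ZZ\wr\ZZ$.
\end{notation}

A fibre of $T$ may specialize $u$ to an element that depends on the $a_n$. The next lemma shows that this affects only finitely many of the distances $j-i$.

\begin{lemma}\label{lem:indep}
Let $C\to\kappa$ be a $K$-algebra homomorphism to a field, and let $\xi$ be the image of $u$. There is an integer $N$ with the following property. If
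\[
\prod_{i<j}f_{j-i}(p^i\xi)^{m_{ij}}=1,
\]
where the $m_{ij}$ are integers and almost all are zero, then $m_{ij}=0$ whenever $j-i>N$ and $j-i\notin D$.
\end{lemma}

\begin{proof}
Let $k_n=k_0(p,\xi,a_1,\dots,a_n)$ for $n\geq1$. Its transcendence degree over $k_0(p,\xi)$ is at least $n-1$. So there is $N\geq1$ such that $a_n$ is transcendental over $k_{n-1}$ for all $n>N$.

Suppose that a relation violates the conclusion. Let $n$ be the largest integer outside $D$ for which some $m_{i,i+n}$ is nonzero, so that $n>N$. The factors with $j-i>n$ equal $1$. The factors with $j-i<n$ lie in $k_{n-1}$, as does $c_n$. Hence
\[
\prod_i(p^i\xi-a_n)^{m_{i,i+n}}\in k_{n-1}.
\]
Since $\xi\neq0$, the elements $p^i\xi$ of $k_{n-1}$ are distinct. This contradicts unique factorization in $k_{n-1}[a_n]$.
\end{proof}

\begin{proposition}\label{prop:noeth}
The ring $R$ is a strongly noetherian $K$-algebra.
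\end{proposition}

\begin{proof}
Let $Z$ be a commutative noetherian $K$-algebra. Since $Z\otimes_KR$ is a skew Laurent extension of $Z\otimes_KT$, it suffices to show that $Z\otimes_KT$ is noetherian. This is a quantum torus over $Z\otimes_KC$, which is a localization of $Z[u]$ and so is noetherian. By Proposition~\ref{prop:fibres} and Theorem~\ref{thm:torus}, we need only show that no fibre has an isotropic subgroup of infinite rank.

Consider a fibre, with residue field $\kappa$, and take $\xi$ and $N$ from Lemma~\ref{lem:indep}. In this fibre,
\begin{equation}\label{eq:q}
q(\mu,\nu)=\prod_{i<j}f_{j-i}(p^i\xi)^{\mu_i\nu_j-\mu_j\nu_i},
\end{equation}
where $\mu_i$ denotes the coefficient of $e_i$ in $\mu$. Suppose that $H$ is isotropic of infinite rank. We can choose inductively elements $\mu^{(r)}\in H$ and integers $i_r$, for $r\geq1$, such that
\[
\mu^{(r)}_{i_r}\neq0,\qquad \mu^{(r)}_{i_l}=0\ \text{ for }l<r.
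\]
The $i_r$ are distinct. For $l<r$, the $2\times2$ minor of $\mu^{(l)},\mu^{(r)}$ in the positions $i_l,i_r$ is $\mu^{(l)}_{i_l}\mu^{(r)}_{i_r}\neq0$. As $q(\mu^{(l)},\mu^{(r)})=1$, Lemma~\ref{lem:indep} shows that $|i_r-i_l|$ either lies in $D$ or is at most $N$. An infinite subset of $\{i_r\}$ whose elements are more than $N$ apart is therefore a clique. This contradicts Lemma~\ref{lem:clique}.
\end{proof}

\begin{lemma}\label{lem:simple}
The ring $R$ is a simple domain. It is generated as a $\kk$-algebra by $u^{\pm1}$, $x_0^{\pm1}$ and $t^{\pm1}$, and it is not finitely presented.
\end{lemma}

\begin{proof}
The ring $T$ is a directed union of iterated skew Laurent extensions of $C$, so $T$ and $R$ are domains.

Let $R_0$ be the $\kk$-subalgebra generated by the six listed elements. It contains $x_i^{\pm1}=t^ix_0^{\pm1}t^{-i}$, and by \eqref{eq:rels} it contains every $f_n(p^iu)^{\pm1}$. So it remains to check that $K\subseteq R_0$ when $K\neq\kk$. For odd $n$, the ring $R_0$ contains
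\[
\bigl(f_n(pu)-f_n(u)\bigr)u^{-1}=(p-1)c_n,
\]
and these elements exhaust $K^\times$. Thus $R_0=R$.

Let $I$ be a nonzero ideal of $R$. Conjugation by $u$ acts on the spaces $Tt^m$ by distinct scalars, so $I\cap T\neq0$. Choose a nonzero element $b=\sum b_\mu x^\mu$ of $I\cap T$, where $b_\mu\in C$, with as few terms as possible. Multiplying by a monomial, we may assume that $b_0\neq0$. For each $j$, the element $x_j^{-1}bx_j-b$ has fewer terms, so it vanishes. Hence $q(\mu,e_j)=1$ for all $j$ whenever $b_\mu\neq0$.

If such a $\mu$ had $\mu_i\neq0$, we could take $j$ beyond the support of $\mu$ with $j-i$ odd and large. Then \eqref{eq:q} would contradict Lemma~\ref{lem:indep} for $\kappa=K(u)$. So $b\in C$. Now $I\cap K[u^{\pm1}]$ is a nonzero ideal that is stable under $u\mapsto pu$. It therefore contains a power of $u$, and $I=R$.

Finally, suppose that $R$ is finitely presented. Then it has a finite set of defining relations in the six generators above. For some $m$, every word occurring in these relations can be rewritten, by moving the powers of $t$ to the right, as an element of $C_q[\ZZ e_{-m}+\dots+\ZZ e_m]$ times a power of $t$. Choose an odd $n>2m$. Define $R'$ in the same way as $R$, over the same ring $C$, but with $f_n$ replaced by $1$ in \eqref{eq:rels}. The subtorus just mentioned is unchanged, so the defining relations hold in $R'$. We obtain a homomorphism $R\to R'$ that preserves the generators. It kills the nonzero element $x_0x_n-x_nx_0$, which contradicts the simplicity of $R$.
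\end{proof}

It remains to estimate the Krull dimension.

\begin{notation}\label{not:M} [$F_s$, $M_s$]
Let $s$ be a finite strictly decreasing sequence of ordinals less than $\alpha$, possibly empty. Let
\[
F_s=\{4^m\mid s_m\text{ is an initial segment of }s\},\qquad
M_s=R\Big/\sum_{i\in F_s}R(x_i-1).
\]
The set $F_s$ is a clique, so $K[x_i^{\pm1}: i\in F_s]$ is a commutative Laurent polynomial ring. The ring $R$ is free over it on each side, and $M_s$ is induced from its trivial module. In particular, $M_s\neq0$.
\end{notation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:noeth} and Lemma~\ref{lem:simple}, only the assertion about Krull dimension is left. Let $h(s)$ be the last entry of $s$, with $h(\varnothing)=\alpha$. We show by induction on $h(s)$ that $\Kdim M_s\geq h(s)$. This is clear if $h(s)=0$.

Let $\gamma<h(s)$, and let $s'$ be $s$ followed by $\gamma$. Then $F_{s'}=F_s\cup\{j\}$ for some $j\notin F_s$. Consider the exact sequence
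\[
0\longrightarrow K[x_j^{\pm1}]\xrightarrow{\ x_j-1\ }K[x_j^{\pm1}]\longrightarrow K\longrightarrow0
\]
of modules over $K[x_i^{\pm1}: i\in F_{s'}]$, on which $x_i$ acts as $1$ for $i\in F_s$. Inducing it to $R$ gives an exact sequence
\[
0\longrightarrow M_s\longrightarrow M_s\longrightarrow M_{s'}\longrightarrow0.
\]
So $M_s$ has an infinite descending chain of submodules whose factors are all isomorphic to $M_{s'}$. By the definition of Krull dimension and the inductive hypothesis,
\[
\Kdim M_s>\Kdim M_{s'}\geq\gamma .
\]
This holds for all $\gamma<h(s)$, which completes the induction. Since $M_\varnothing=R$, the left Krull dimension of $R$ is at least $\alpha$. The same argument applies to right modules.
\end{proof}

\section{An upper bound for the Krull dimension}\label{BOUND}

The following observation shows that, over $\CC$, Theorem~\ref{thm:main} reaches as far as it can.

\begin{proposition}\label{prop:countable}
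An affine left noetherian $\CC$-algebra $A$ has countable left Krull dimension.
\end{proposition}

\begin{proof}
The algebra $A$ has countable dimension, so its structure constants lie in a countable subfield $F$, and $A=A_0\otimes_F\CC$ for an $F$-algebra $A_0$. Thus $\Aut(\CC/F)$ acts on $A$ by ring automorphisms. Two points of $\CC^n$ that satisfy the same polynomial equations over $F$ lie in the same orbit. So there are only countably many orbits of finite subsets of $A$, and hence only countably many orbits of left ideals. It follows that only countably many ordinals have the form $\Kdim A/I$.

On the other hand, let $\gamma\leq\Kdim A$, and choose a left ideal $I$ that is maximal subject to $\Kdim A/I\geq\gamma$. Every proper quotient of $A/I$ has Krull dimension less than $\gamma$, so $\Kdim A/I=\gamma$. Therefore $\Kdim A$ is countable.
\end{proof}

\section{Further consequences}\label{CONSEQ}

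In this section $\kk$ is uncountable, so that $K=\kk$.

\begin{proposition}\label{prop:gldim}
If $s$ has length $m$, then $M_s$ has projective dimension $m$ and $\operatorname{Ext}^m_R(M_s,R)\neq0$. Hence the global and injective dimensions of $R$ are infinite.
\end{proposition}

\begin{proof}
Inducing the Koszul complex on the elements $x_i-1$, for $i\in F_s$, gives a free resolution of $M_s$ of length $m$. It shows that
\[
\operatorname{Ext}^m_R(M_s,R)\cong R\Big/\sum_{i\in F_s}(x_i-1)R\neq0 .
\]
Since $\alpha$ is infinite, every length $m$ occurs.
\end{proof}

\begin{proposition}\label{prop:tensor}
Let $A$ be a $\kk$-algebra that is a crossed product by a group $G$, with $\kk\subseteq A_1$. Suppose that $G$ has a free abelian subgroup $\Lambda$ of infinite rank for which $A_\Lambda$ is a quantum torus $C_q[\Lambda]$ over $C=A_1\neq0$. Then $A\otimes_\kk A^{\op}$ is not noetherian. In particular, $R\otimes_\kk R^{\op}$ is not noetherian.
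\end{proposition}

\begin{proof}
The ring $A\otimes_\kk A^{\op}$ is a crossed product by $G\times G^{\op}$. The subring belonging to the diagonal copy of $\Lambda$ is the quantum torus over $C\otimes_\kk C$ with bicharacter $q\otimes q^{-1}$. The multiplication map $C\otimes_\kk C\to C$ induces a surjection from this torus onto a commutative Laurent polynomial ring in infinitely many variables. Now apply Lemma~\ref{lem:crossed}(a).
\end{proof}

The algebra $R$ depends on infinitely many parameters. Our last result shows that a quantum torus of infinite rank also fits inside a noetherian algebra given by finitely many relations. For this we replace $\ZZ\wr\ZZ$ by Baumslag's group.

\begin{notation}\label{not:Baumslag} [$\Omega$, $\Gamma$, $G$, $\omega$, $\chi$, $g$, $C'$, $T'$, $S$]
Let $\Omega=\ZZ[z^{\pm1},(1+z)^{-1}]$. By partial fractions, this is a free abelian group of infinite rank. Let $\Gamma\cong\ZZ^2$ be the group of units generated by $z$ and $1+z$. The group $G=\Omega\rtimes\Gamma$ contains $\ZZ\wr\ZZ$ and is finitely presented \cite{Ba}.

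The ring of symmetric elements of $\Omega\otimes_\ZZ\Omega$ is the Laurent polynomial ring in $z_1z_2$ and $(1+z_1)(1+z_2)$. We identify it with $\ZZ\Gamma$ by $\gamma\mapsto\gamma(z_1)\gamma(z_2)$. Define $\omega:\Omega\times\Omega\to\ZZ\Gamma$ by
\[
\omega(\mu,\nu)=\frac{\mu(z_1)\nu(z_2)-\nu(z_1)\mu(z_2)}{z_1-z_2}.
\]
This form is alternating and satisfies $\omega(\gamma\mu,\gamma\nu)=\gamma\,\omega(\mu,\nu)$. If $\mu\neq0$, then the kernel of $\omega(\mu,-)$ has rank one.

Choose $p_1,p_2,b_1,b_2,b_3\in\kk$ algebraically independent over the prime field $k_0$. Let $\chi:\Gamma\to\kk^\times$ send $z$ to $p_1$ and $1+z$ to $p_2$. Put $g(u)=(u-b_1)(u-b_2)(u-b_3)$, and let $C'$ be the localization of $\kk[u^{\pm1}]$ at all the elements $g(\chi(\gamma)u)$. For $m=\sum m_\gamma\gamma\in\ZZ\Gamma$, write
\[
g^m=\prod_\gamma g(\chi(\gamma)u)^{m_\gamma}.
\]
Let $T'$ be the $C'$-algebra with basis $\{X^\mu\}_{\mu\in\Omega}$ and product $X^\mu X^\nu=g^{\omega(\mu,\nu)}X^{\mu+\nu}$. It is a quantum torus with bicharacter $g^{2\omega}$. The group $\Gamma$ acts on $T'$ by $\gamma(u)=\chi(\gamma)u$ and $\gamma(X^\mu)=X^{\gamma\mu}$. Let $S$ be the skew group ring $T'\rtimes\Gamma$. It is a crossed product of the principal ideal domain $C'$ by $G$.
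\end{notation}

\begin{lemma}\label{lem:finrank}
Let $C'\to\kappa$ be a $\kk$-algebra homomorphism to a field. The group of all $m\in\ZZ\Gamma$ for which $g^m$ maps to $1$ has finite rank.
\end{lemma}

\begin{proof}
We may assume that $\kappa$ is algebraically closed. Let $\xi$ be the image of $u$, put $w_r=b_r/\xi$, and let $F$ be the algebraic closure of $k_0(p_1,p_2)$ in $\kappa$. It suffices to consider those $m$ with $\sum m_\gamma=0$. For these the condition reads
\begin{equation}\label{eq:w}
\prod_{r=1}^3\prod_\gamma\bigl(\chi(\gamma)-w_r\bigr)^{m_\gamma}=1 .
\end{equation}

The field $F(w_1,w_2,w_3)$ contains $b_1/b_3$ and $b_2/b_3$, so it has transcendence degree at least $2$ over $F$. On the set of those $w_r$ that are not in $F$, algebraic dependence over $F$ is an equivalence relation with at least two classes. One of the classes is a singleton, say $\{w_1\}$.

Let $Y$ be a smooth variety over $F$ with function field $F(w_1,w_2,w_3)$, on which the $w_r$ are regular. If $r\neq1$ and $w_r\notin F$, then $(w_1,w_r):Y\to\mathbb A^2$ is dominant. After shrinking $Y$, we may assume that the nonempty fibres of these maps have codimension $2$.

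For all $\gamma$ outside a finite set, which does not depend on $m$, the divisor $w_1=\chi(\gamma)$ on $Y$ is nonempty. On any component of it, the only factor $\chi(\gamma')-w_r$ that vanishes identically is $\chi(\gamma)-w_1$. Taking the order of \eqref{eq:w} along such a component gives $m_\gamma=0$. So all the elements $m$ under consideration are supported on one finite set.
\end{proof}

\begin{theorem}\label{thm:fp}
The $\kk$-algebra $S$ is finitely presented and strongly noetherian, and $S\otimes_\kk S^{\op}$ is not noetherian.
\end{theorem}

\begin{proof}
Let $Z$ be a commutative noetherian $\kk$-algebra. Suppose that a fibre of $Z\otimes_\kk T'$ has an isotropic subgroup $H$ of infinite rank, and choose a nonzero $\mu\in H$. Then $2\omega(\mu,H)$ has infinite rank, contrary to Lemma~\ref{lem:finrank}. So $Z\otimes_\kk T'$ is noetherian by Theorem~\ref{thm:torus} and Proposition~\ref{prop:fibres}, and $Z\otimes_\kk S$ is noetherian by Lemma~\ref{lem:crossed}(b). The last assertion of the theorem follows from Proposition~\ref{prop:tensor}.

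It remains to give a finite presentation. The algebra $C'\rtimes\Gamma$ is finitely presented, since it is obtained from $\kk[u^{\pm1}]\rtimes\Gamma$ by adjoining an inverse of $g$. Fix a finite presentation of $G$ on the element $1\in\Omega$ and the two generators of $\Gamma$. Evaluated in $S$, with $1\in\Omega$ lifted to $X=X^1$, each relator is a unit of $C'$. Let $S'$ be the algebra obtained from $C'\rtimes\Gamma$ by adjoining $X^{\pm1}$, subject to $Xu=uX$ and to the finitely many equations that give the values of these relators.

In $S'$, the element $X$ and the elements of $\Gamma$ normalize $C'$. Together with the units of $C'$ they generate a group whose quotient by those units is a homomorphic image of $G$. Hence $S'$ is spanned over $C'$ by one word for each element of $G$. These words map to a $C'$-basis of $S$, so the natural map $S'\to S$ is an isomorphism.
\end{proof}

Parts (a), (b) and (c) of Corollary~\ref{cor:main} follow from Proposition~\ref{prop:gldim}, Proposition~\ref{prop:tensor} and Theorem~\ref{thm:fp}, respectively.

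\begin{thebibliography}{ASZ}

\bibitem[ASZ]{ASZ} M. Artin, L. W. Small and J. J. Zhang, \emph{Generic flatness for strongly noetherian algebras}, J. Algebra \textbf{221} (1999), 579--610.

\bibitem[Ba]{Ba} G. Baumslag, \emph{A finitely presented metabelian group with a free abelian derived group of infinite rank}, Proc. Amer. Math. Soc. \textbf{35} (1972), 61--62.

\bibitem[Be]{Be} J. P. Bell, \emph{Noetherian algebras over algebraically closed fields}, J. Algebra \textbf{310} (2007), 148--155.

\bibitem[Br]{Br} C. J. B. Brookes, \emph{Crossed products and finitely presented groups}, J. Group Theory \textbf{3} (2000), 433--444.

\bibitem[BI]{BI} L. Buzaglo and C. Ingalls, \emph{Lie subalgebras of vector fields on curves}, arXiv:2606.21748.

\bibitem[GR]{GR} R. Gordon and J. C. Robson, \emph{Krull dimension}, Mem. Amer. Math. Soc. \textbf{133} (1973).

\bibitem[Gr]{Gr} B. Greenfeld, \emph{Affine Noetherian algebras, filtrations and presentations}, preprint.

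\bibitem[Ha]{Ha} P. Hall, \emph{Finiteness conditions for soluble groups}, Proc. London Math. Soc. (3) \textbf{4} (1954), 419--436.

\bibitem[Ma]{Ma} O. Mathieu, \emph{Weakly Noetherian Lie algebras and the Sierra--Walton conjecture}, arXiv:2605.18116.

\bibitem[MP]{MP} J. C. McConnell and J. J. Pettit, \emph{Crossed products and multiplicative analogues of Weyl algebras}, J. London Math. Soc. (2) \textbf{38} (1988), 47--55.

\bibitem[MR]{MR} J. C. McConnell and J. C. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Graduate Studies in Mathematics 30, Amer. Math. Soc., 2001.

\bibitem[PS]{PS} D. S. Passman and L. W. Small, \emph{Ore extensions that are affine Noetherian but not stably Noetherian}, Math. Proc. R. Ir. Acad. \textbf{114A} (2014).

\bibitem[RS]{RS} R. Resco and L. W. Small, \emph{Affine Noetherian algebras and extensions of the base field}, Bull. London Math. Soc. \textbf{25} (1993), 549--552.

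\bibitem[SW]{SW} S. J. Sierra and C. Walton, \emph{The universal enveloping algebra of the Witt algebra is not noetherian}, Adv. Math. \textbf{262} (2014), 239--260.

\bibitem[SZ]{SZ} D. R. Stephenson and J. J. Zhang, \emph{Growth of graded noetherian rings}, Proc. Amer. Math. Soc. \textbf{125} (1997), 1593--1605.

\end{thebibliography}

\end{document}
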